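\documentclass[11pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hidelinks]{hyperref}
\setlist{itemsep=2pt,topsep=4pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{informaltheorem}{Main theorem (informal)}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathcal F}\newcommand{\Fq}{\mathbb F_q}
\newcommand{\A}{\mathcal A}\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}\newcommand{\T}{\mathcal T}
\newcommand{\Hol}{\operatorname{Holant}^{*}}
\newcommand{\GL}{\operatorname{GL}}\newcommand{\End}{\operatorname{End}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\ONE}{\mathsf{ONE}}\newcommand{\EQ}{\mathsf{EQ}}
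\newcommand{\shP}{\#\mathrm{P}}\newcommand{\ot}{\otimes}
\newcommand{\Gb}{\overline G}
\title{A Planar Dichotomy for Holant$^*$ on Every Finite Domain\\ and in Every Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify $\Hol(\F)$ for every finite set $\F$ of signatures on a finite domain, with weights in the algebraic closure of $\mathbb Q$ or of $\mathbb F_p$. The signatures need not be symmetric. Either the problem has a polynomial-time algorithm on all graphs, or it is $\shP$-hard ($\#_p\mathrm P$-hard in characteristic $p$) already on planar graphs. Thus planarity creates no tractable case on any domain once unaries are free. The characteristic creates exactly one new algorithm. Outside characteristic two, a short list of reductions evaluates every instance of a tractable problem. In characteristic two the same reductions leave networks of principal minors of symmetric matrices, with two or four colors on each edge, and each of these is a single determinant. The proof attaches an algebraic group of slices to the input network. A tensor decomposition preserved by this group gives a wire that can be removed. Otherwise the closure of the group contains a Boolean plane, which yields either hardness or the determinantal coordinates.
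\end{abstract}

\section{Introduction}

Color the edges of a graph with $0$ and $1$. Give a vertex weight one if at most one incident edge has color $1$, and weight zero otherwise. The sum over all colorings of the product of the weights is the number of matchings. It is $\shP$-hard to compute even on planar graphs \cite{Jer}, but its parity is a determinant. Replace ``at most one'' by ``exactly one'', and the planar problem becomes tractable over the integers. So both the drawing of the graph and the characteristic of the field can supply algorithms. In $\Hol(\F)$ the edges have $d$ colors, and each vertex carries a signature from $\F$ or an arbitrary unary signature. What can planarity and the characteristic contribute when $d$ is arbitrary?

For complex weights on general graphs, the classification began with the Boolean theorem of Cai, Lu and Xia \cite{CLX}. Cai and Ihm treated symmetric signatures on three colors \cite{CI}. Li settled the four-color conjecture of Liu, Fan and Cai \cite{LFC} by studying the group generated by the slices of a real symmetric ternary signature \cite{Li4}, and then classified real symmetric signatures on every domain \cite{Li}. Zhou has since proved a dichotomy for all finite sets of complex signatures on every domain, with no unaries assumed \cite{Zhou}. Its hard instances are covers of a fixed graph and need not be planar.

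Much less is known in the two directions of our example. The planar dichotomy of Cai, Fu, Guo and Williams concerns symmetric Boolean signatures \cite{CFGW}. On arbitrary domains there are planar dichotomies for graph homomorphisms with nonnegative weights \cite{CMY,LM} and for $\Hol$ with one real symmetric ternary signature \cite[Theorem~2.3]{Li}. For planar counting problems in general, tractability is undecidable \cite{Und}. In characteristic two, Guo, Lu and Valiant classified symmetric Boolean signatures \cite{GLV}. Positivity is an obstacle to extending the higher-domain proofs. They obtain semisimple algebras from a Euclidean or Hermitian norm, and a field of characteristic $p$ has no such norm.

We use only gadgets that are trees, so every gadget is planar. As in \cite{Zhou}, we give each edge of the input its own vector space, pass to limits under changes of basis, move matrix algebras along edges, and compute over finite fields. An averaging argument in the style of Kempf \cite{Kempf} replaces the norm. We then extend Li's slice group to the reduced network. Its slices may all be singular, so the group acts on the image of a long generic path.

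\subsection{Our Contribution}

We answer the question for all finite sets of signatures (Theorems~\ref{thm:main} and~\ref{thm:structure}).

\begin{informaltheorem}
Let $\F$ be a finite set of signatures with algebraic weights, on any finite domain and in any characteristic. If the tree gadgets of $\F$ degenerate to one fixed Boolean problem, then $\Hol(\F)$ is hard on planar graphs. Otherwise it can be evaluated in polynomial time on all graphs. The algorithm simplifies the network until nothing is left or, in characteristic two, until only determinants are left.
\end{informaltheorem}

In characteristic zero, Zhou's theorem already classifies $\F$ with any finite set of unaries on general graphs. What is new there is hardness on planar graphs. In characteristic two, the determinant algorithm is in substance the matchgate algorithm \cite{Val,GLV}. What is new is that no larger domain requires anything further.

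\begin{table}[ht]
\centering\small
\caption{Selected dichotomies.}
\smallskip
\begin{tabular}{@{}lcllll@{}}
\toprule
Work & Domain & Signatures & Weights & Unaries & Graphs\\
\midrule
Cai, Lu and Xia \cite{CLX} & 2 & Any & Complex & Free & General\\
Cai et al.\ \cite{CFGW} & 2 & Symmetric & Complex & -- & Planar\\
Guo, Lu and Valiant \cite{GLV} & 2 & Symmetric & $\mathbb F_2$ & -- & General\\
Li \cite{Li4} & 4 & One symmetric ternary & Real & Free & General\\
Li \cite{Li} & Any & One symmetric ternary & Real & Free & Planar\\
Zhou \cite{Zhou} & Any & Any & Complex & -- & General\\
\textbf{This work} & Any & Any & $\overline{\mathbb Q}$, $\overline{\mathbb F}_p$ & Free & Both\\
\bottomrule
\end{tabular}
\end{table}

\section{Preliminaries and the dichotomy theorem}

\paragraph{Counting problem.} Let $k$ be the algebraic closure of $\mathbb Q$ or of $\mathbb F_p$. A signature of arity $r$ is a function $[d]^r\to k$. An instance of $\Hol(\F)$ is a finite multigraph $\Omega$ with ordered half-edges at each vertex $v$, and a signature $f_v$ that is unary or belongs to $\F$. Its value is
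\[
 Z(\Omega)=\sum_{\sigma\colon E(\Omega)\to[d]}\ \prod_v f_v(\sigma_v).
\]
The instance is planar if it has a plane drawing in which all these orders are counterclockwise. In characteristic zero the unaries lie in any fixed number field containing the entries of $\F$. In characteristic $p$ they lie in a finite extension of the field generated by those entries, which the input specifies by an irreducible polynomial. \emph{Hard} means $\shP$-hard in characteristic zero and $\#_p\mathrm P$-hard in characteristic $p$, under polynomial-time Turing reductions. Closures and limits refer to the Zariski topology. A property is \emph{generic} if it holds on a dense open set.

\paragraph{The criterion.} A \emph{gadget} is obtained by joining signatures of $\F$ along a finite tree, attaching unaries to some free legs, and multiplying by a scalar. Let $\ONE$ and $\EQ$ be the Boolean ternary signatures ``exactly one input is $1$'' and ``all inputs are equal''. Put $\mathbf t=\EQ$ in characteristic two and $\mathbf t=\ONE$ otherwise. Let $b_1,\ldots,b_m$ list the integer $2\times2$ matrices with entries in $[-8,8]$, and put
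\[
 \mathbf h=(\mathbf t,b_1,\ldots,b_m).
\]
A \emph{gadget tuple} on $V=k^d$ consists of a ternary gadget $T\in(V^*)^{\ot3}$ and binary gadgets $B_1,\ldots,B_m\in V^{\ot2}$. The group $\GL(V)$ acts on such tuples. We regard $\mathbf h$ as a tuple on $V$ by padding it with zeros.

\begin{definition}\label{def:wild}
The set $\F$ is \emph{wild} if $d\ge2$ and $\mathbf h$ lies in the closure of the set of $\GL(V)$-translates of its gadget tuples. Otherwise $\F$ is \emph{tame}.
\end{definition}

\begin{theorem}[Planar dichotomy in every characteristic]\label{thm:main}
Let $\F$ be a finite set of $k$-valued signatures on a finite domain.
\begin{enumerate}
\item If $\F$ is tame, then $\Hol(\F)$ has a deterministic polynomial-time algorithm on all instances.
\item If $\F$ is wild, then $\Hol(\F)$ is hard on planar instances.
\end{enumerate}
\end{theorem}

A minor-closed class either contains every planar graph or has bounded treewidth \cite{RS}. Dynamic programming handles the second case, so we obtain the following.

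\begin{corollary}
On a minor-closed class of graphs, $\Hol(\F)$ is hard if $\F$ is wild and the class has unbounded treewidth. In all other cases it has a polynomial-time algorithm.
\end{corollary}

\paragraph{Networks.} From here until Section~\ref{sec:hard} we take $k=\overline{\mathbb F}_p$, so every invertible matrix has finite order. A \emph{network} is a finite multigraph with a space $V_e$ for each directed edge $e$, where $V_{\bar e}=V_e^*$ for the reverse edge. Each vertex $v$ carries a multilinear form $f_v$ on the spaces of the edges entering it, which we call its \emph{legs}. The value of the network is the full contraction.

A \emph{tree} is a finite connected set of vertices in the universal cover. Its \emph{leaves} are the edges entering it from outside. Contraction gives a tensor on the leaves. A gadget is a scalar multiple of such a tensor, with vectors substituted at some leaves. A \emph{limit gadget} is a limit of gadgets whose open leaves lie over prescribed edges. Joining limit gadgets along a tree gives a limit gadget.

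A network is wild if the condition of Definition~\ref{def:wild} holds on some $V_e$, for gadgets $T$ with open leaves over $e$ and $B_i$ with open leaves over $\bar e$. Every instance over a tame set $\F$ is a tame network. We will use the following observation, proved by scaling a complement of $V'$.
\begin{equation}\label{eq:restrict}
\parbox{.85\linewidth}{If all $B_i$ lie in $V'\ot V'$ for a subspace $V'$, then the restriction of the tuple to $V'$, padded with zeros, is a limit of its translates.}
\end{equation}

\paragraph{Tensor factors.} A nonzero tensor is \emph{concise} in a leg if no nonzero vector in that leg annihilates it. A network is concise if all its tensors are concise in all legs, and then so are its tree tensors. A nonzero tensor is \emph{irreducible} if it is not a product across a nontrivial partition of its legs. The last assertion of the next lemma is an algebraic form of the theorem of Popescu and Rohrlich that Backens applied to Holant problems \cite{Bac}.

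\begin{lemma}\label{lem:product}
If every value of a nonzero multilinear map $g$ into $A\ot B$ is a product vector, then $g=\alpha\ot\beta$, where $\alpha$ and $\beta$ are multilinear in complementary sets of arguments. In particular, given two legs of an irreducible tensor, some substitution in the other legs leaves a matrix of rank at least two.
\end{lemma}

\begin{proof}
By unique factorization, a polynomial matrix of rank one is a polynomial column times a polynomial row. Factors of a multihomogeneous polynomial are multihomogeneous, and their degrees add.
\end{proof}

\begin{lemma}[Factorizations split the edges]\label{lem:split}
Join tensors along a tree, and suppose each is concise in its contracted legs. Suppose the result is a product of factors, indexed by $a$, on disjoint sets of leaves. Then each internal edge has a decomposition $V_e=\bigotimes_aV_{e,a}$, and each vertex tensor is a product of tensors $f_a$. Here $f_a$ involves only the spaces $V_{e,a}$ and leaves of the $a$th factor. The decomposition of $V_e$ depends only on the half of the tree behind $e$ and on the partition of its leaves.
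\end{lemma}

\begin{proof}
Both halves are concise at $e$. Hence the half behind $e$ identifies $V_e^*$ with the \emph{support} of the total tensor on the leaves of that half, that is, with the image of the corresponding flattening. The support of a product is the product of the supports. This decomposes $V_e$, and both halves become products. The total tensor is obtained from any vertex tensor by applying products of injective maps to its contracted legs. Apply their left inverses.
\end{proof}

\paragraph{Slices and walks.} An edge $e'$ \emph{follows} $e$ if it leaves the head $v$ of $e$ and $e'\ne\bar e$. Substituting vectors in the other legs of $f_v$ gives a \emph{slice} $V_e\to V_{e'}$. A \emph{walk} $\omega=(e_0,\ldots,e_n)$ has $n\ge1$, and each of its edges follows the previous one. It is closed if $e_n=e_0$. In a connected graph of minimum degree at least three, there is a walk from any directed edge to any directed edge.

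Let $L_\omega$ be the span of the products of slices along $\omega$. In a concise network, the images of the maps in $L_\omega$ span $V_{e_n}$, and their common kernel is zero. An operator $z\in\End(V_{e_0})$ \emph{passes along} $\omega$ if some $z^\omega$ satisfies $Mz=z^\omega M$ for all $M\in L_\omega$.

\begin{lemma}\label{lem:pass}
In a concise network the following hold.
\begin{enumerate}
\item The operators passing along $\omega$ form a unital algebra, on which $z\mapsto z^\omega$ is an injective homomorphism.
\item If $z$ passes along $\omega$ followed by $\omega'$, then $z$ passes along $\omega$ and $z^\omega$ passes along $\omega'$.
\item If $z$ and $z'$ pass from $e$ to two different following edges, then they commute.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion follows from the two properties of $L_\omega$ just stated. For the second, $\sum M_ix_i=0$ implies $M'\sum M_izx_i=0$ for all $M'\in L_{\omega'}$, and hence $\sum M_izx_i=0$. Thus $z^\omega$ is well defined. For the third, move $z$ and $z'$ to their two different legs. This shows that $zz'$ and $z'z$ have the same effect on $f_v$, and conciseness gives $zz'=z'z$.
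\end{proof}

For an infinite walk $r$, let $\W(r)$ be the algebra of operators that pass along all its initial segments. It is defined by linear equations over any field of definition of the network.

\section{The tractable networks}\label{sec:tract}

We first describe the networks that a determinant evaluates. We then give reductions that apply to every tame network.

\subsection{Evaluation by a determinant}

Let $p=2$ in this subsection. We index a Boolean tensor $\psi$ by the set of inputs equal to $1$. Call $\psi$ \emph{determinantal} if, after negating some inputs, $\psi(S)=c\det A[S]$ for a scalar $c$ and a symmetric matrix $A$. Here $A[S]$ is the principal submatrix on $S$. For a ternary tensor put
\[
 \kappa(\psi)=\psi_{000}\psi_{111}+\psi_{100}\psi_{011}+\psi_{010}\psi_{101}+\psi_{001}\psi_{110}.
\]
This is the mixed coefficient of the determinant of its pencil of slices. Thus $\kappa(\psi)\ne0$ exactly when the pencil has two distinct roots, that is, when $\psi$ is in the $\GL_2^3$-orbit of $\EQ$. On two copies of a tensor, let $\tau_i$ exchange the two $i$th legs, and put $\Lambda=\sum_i(1+\tau_i)$.

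The next lemma collects known facts in the form we need. For the equations see \cite{GM,AV}. The rank assertion is the counterpart of Chen's theorem for matchgates \cite{Chen}.

\begin{lemma}\label{lem:det}
The following are equivalent for a Boolean tensor $\psi$.
\begin{enumerate}[label=(\roman*)]
\item Every substitution of vectors in all but three legs gives a tensor with $\kappa=0$.
\item $\Lambda(\psi\ot\psi)=0$.
\item $\psi$ is determinantal.
\end{enumerate}
The class is closed under products and contractions. Every flattening of a nonzero member has rank $2^j$ for some $j$. Substituting vectors in all but $j$ suitable legs on each side leaves an invertible matrix.
\end{lemma}

\begin{proof}
Products and contractions preserve (ii), since the two terms belonging to a contracted edge cancel. Unary and binary tensors satisfy (ii). For a ternary tensor, $\tau_1\tau_2\tau_3$ fixes $\psi\ot\psi$, so each $\tau_i$ fixes $\Lambda(\psi\ot\psi)$. By the binary case, an entry of $\Lambda(\psi\ot\psi)$ vanishes if the two copies agree on some leg. The remaining entries all equal $\kappa(\psi)$. Thus (ii) implies (i), and $\ONE$ satisfies (ii).

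In the determinant of a symmetric matrix, each permutation other than an involution cancels its inverse. Modulo the squares $x_i^2$ this gives
\begin{equation}\label{eq:match}
 \sum_S\det A[S]\prod_{i\in S}x_i=\prod_i(1+a_{ii}x_i)\prod_{i<j}(1+a_{ij}^2x_ix_j).
\end{equation}
This sum over matchings is a network of copies of $\ONE$ with unary and binary tensors. So (iii) implies (ii).

Suppose (i) holds and $\psi\ne0$. Negate inputs and scale so that $\psi(\emptyset)=1$. If $|S|\ge3$, keep three legs of $S$, substitute $(1,x_i)$ in its other legs, and substitute $(1,0)$ outside $S$. The coefficient of $\prod x_i$ in the equation $\kappa=0$ expresses $\psi(S)$ by values on smaller sets. Some symmetric $A$ has the right minors on all sets of size at most two, and hence on all sets. This proves (iii).

For a flattening, the factors of \eqref{eq:match} that involve only one side act invertibly. The other factors give the matrix $\bigoplus_s\bigwedge^sC$, where $C=(a_{ij}^2)$ is the block between the two sides. Its rank is $2^j$ for $j=\operatorname{rank}C$. Keep the legs of a nonsingular $j\times j$ submatrix of $C$ and set the others to $0$.
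\end{proof}

\begin{lemma}\label{lem:eval}
A network of determinantal tensors over a finite field of characteristic two can be evaluated in polynomial time.
\end{lemma}

\begin{proof}
Read $c_v$ and $A_v$ from each table as in the preceding proof. After the negations, each edge is an equality or a disequality. Replace an equality edge by two disequality edges with a binary equality vertex between them. This vertex is determinantal without negations. Let $A=\bigoplus_vA_v$, and let $C$ be the incidence matrix of half-edges and edges. By the Cauchy--Binet formula and the symmetry of $A$,
\[
 \det(C^TAC)=\sum_S(\det C_S)^2\det A[S].
\]
The row minor $\det C_S$ is one if $S$ contains one half of each edge, and is zero otherwise. Hence the value is $\det(C^TAC)\prod_vc_v$.
\end{proof}

For example, the principal minors of a symmetric $6\times6$ matrix form a ternary signature on four colors. Every unary on four colors is a binary Boolean tensor, so this signature has a tractable $\Hol$ problem.

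\subsection{Reduction of a tame network}

Fix bounds on the dimensions and arities, with $\dim V_e\le d$. In this subsection and the next section, polynomial time means polynomial in $q$ and the size of a network over $\Fq$. In particular we may enumerate all subspaces, subalgebras and bases associated with one vertex.

\begin{definition}
A network over $\Fq$ is \emph{reduced} if it satisfies the following conditions.
\begin{enumerate}[label=(R\arabic*)]
\item It is connected and concise, all degrees are at least three, and all dimensions are at least two.
\item Every tree tensor is irreducible.
\item No $\W(r)$ is isomorphic to a matrix algebra $M_a(k)$ with $a\ge2$.
\item It has no \emph{labeling} over $\mathbb F_{q^{d!}}$. A labeling decomposes every $V_e$ into $c\ge2$ nonzero summands, dually for $\bar e$, so that each $f_v$ is a direct sum of $c$ tensors, each on one summand of every leg.
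\item If $\nu$ is a closed walk with $L_\nu L_\nu=L_\nu$, then the algebra $L_\nu$ is semisimple.
\end{enumerate}
\end{definition}

An algebra as in (R5) contains the identity operator, since its images span the space.

\begin{proposition}\label{prop:reduce}
The evaluation of a tame network over $\Fq$ reduces in polynomial time to the evaluation of tame reduced networks over extensions of bounded degree.
\end{proposition}

We give a step for each failed condition. A \emph{degeneration} of a network is a limit of its translates under the product of the groups $\GL(V_e)$, one for each edge. It has the same value. Its gadget tuples are limits of translates of the original tuples, so it inherits tameness.

\paragraph{Elementary steps.} Treat components separately, and return zero if a tensor is zero. Contract a vertex of degree at most two into another vertex adjacent to it, or evaluate its component if there is none. Delete an edge of dimension one by substituting dual basis vectors. These steps create no new gadgets. If a nonzero subspace $N\subset V_e$ annihilates the tensor at the head of $e$, replace $V_e$ by $V_e/N$. Up to padding, this is the degeneration that scales $N$ to zero. We assume (R1) in the remaining steps.

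\paragraph{Refinements.} A \emph{refinement} writes each $V_e$ as a tensor product, dually for $\bar e$, and each $f_v$ as a product of \emph{pieces}. Each piece may use at most one factor of each leg. The pieces form a concise network $\Omega'$ with the same value. Lift $\Omega'$ to the universal cover of $\Omega$. Its components, called \emph{strands}, project isomorphically onto subtrees. The refinement is \emph{thin} if the intersections of these subtrees for distinct strands have bounded diameter, or if all strands but one are lines.

\begin{lemma}\label{lem:thin}
A thin refinement of a tame network is tame.
\end{lemma}

\begin{proof}
Suppose $\Omega'$ is wild on the factor $V'$ of $V_e=V'\ot C$. One of the $b_i$, say $b_1$, is inverse to a slice $\mathbf t(u,\cdot,\cdot)$. Take a gadget tuple of $\Omega'$, written in any basis. Enter $T$ through its first leg, substitute $u$ in one of the other two legs, and attach $B_1$ to the last. Composing $n$ such maps gives $2^n$ chains $Q\in\End(V')$. Their walks start at the same edge and diverge. For a fixed large $n$, thinness ensures that one of these walks is contained in no other strand. Use this $Q$ to replace the tuple by
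\[
 \bigl(T\circ Q^{\ot3},\ (Q^2\ot Q^2)B_1,\ \ldots,\ (Q^2\ot Q^2)B_m\bigr).
\]
For each of the finitely many patterns, this replacement is a polynomial map fixing $\mathbf h$. So $\mathbf h$ is still a limit of translates of the new tuples.

Realize a new tuple in $\Omega$ on the underlying trees, with product vectors at the substituted leaves. Each gadget is then tensored with the contribution of the other strands. For a copy of $Q$ this contribution is $w\ot\xi\in C\ot C^*$, since no other strand joins its two ends. Use the same generic vectors in the outer copies of $Q$ in all binary gadgets, and independent generic vectors elsewhere. Each binary gadget acquires a factor $w\ot w$ and a scalar. On $V'\ot w$, the ternary gadget acquires a scalar. These scalars are products of generic values of trees of concise tensors, so they are nonzero. By \eqref{eq:restrict}, $\Omega$ is wild.
\end{proof}

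\begin{lemma}\label{lem:refine}
If (R2) fails, we can find in polynomial time a thin refinement that divides some vertex into several pieces.
\end{lemma}

\begin{proof}
Call $V_e=A\ot B$ \emph{separable ahead} if some tree entered through $e$ is a product of two tensors, one involving $A$ and the other $B$, on disjoint sets of its other leaves. Trivial decompositions are included. By Lemma~\ref{lem:split}, these decompositions are generated by one rule. If $f_v$ is a product with respect to decompositions of all its legs, and those on the edges following $e$ are separable ahead, then so is the one on $e$. We compute those defined over $\Fq$ by saturation. Let $N$ bound the depths of their witnessing trees.

Factor the tensor of a ball of radius at least $N$ around $e$ into irreducible tensors. This factorization is defined over $\Fq$, and Lemma~\ref{lem:split} decomposes $V_e$. The groupings of its factors are exactly the decompositions over $\Fq$ that are separable ahead for both $e$ and $\bar e$. So the nontrivial factors are independent of the ball, and we can compute them.

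Factor each $f_v$ into irreducible tensors with respect to these finer legs. The resulting pieces are the tensors $f_a$ of Lemma~\ref{lem:split} for a large ball, because a reducible $f_a$ would make the $a$th factor of the ball reducible. We therefore have a refinement. It divides a vertex if some tree is reducible. Two strands through an edge belong to different factors of the ball of radius $N$ around it. They share no leaf of this ball, so the refinement is thin.
\end{proof}

\begin{lemma}[Removing a wire]\label{lem:wire}
If (R3) fails, we can find in polynomial time a thin refinement into a cycle of binary tensors of dimension at least two and a network on the original graph.
\end{lemma}

\begin{proof}
A \emph{state} is a directed edge $e$ with a unital subalgebra of $\End(V_e)$ that is defined over $\Fq$ and isomorphic to some $M_a(k)$ with $a\ge2$. By Lemma~\ref{lem:pass}(3), a state passes in one step to at most one state. By transposition it has at most one predecessor. If $\W(r)$ gives a state, the states along $r$ therefore form a cycle. Thus $r$ repeats a closed walk $\mu$ that is not a proper power. The image of $\W(r)$ after one period again passes along $r$, so it equals $\W(r)$. By following every state we can find a cycle of states whose closed walk is not a proper power.

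Take any such cycle, together with its reverse, which carries the transposed algebras. Two positions over the same directed edge have continuations that eventually diverge. Indeed, the walk is not a proper power, and a walk without backtracking is not a rotation of its reverse. By Lemma~\ref{lem:pass}, the two algebras commute. Central simple algebras over $\Fq$ are split, so each $V_e$ is a tensor product of one factor for each visit and one remaining factor. Each passage through $v$ moves a full matrix algebra from one factor to another. This forces $f_v$ to be a nondegenerate pairing of those factors times a tensor on the rest. The pairings form the required cycle.
\end{proof}

We evaluate the cycle by a trace and discard it.

\paragraph{Labelings.} The summands on one edge determine a labeling, since the summands on the adjacent edges are their images under the slices. So we can find a labeling if one exists, and only then do we enlarge the field. The summands form a network on a $c$-sheeted cover of $\Omega$. The value $Z(\Omega)$ is the sum of the values of its one-sheeted components. A binary gadget of such a component contains a substituted vector, which forces all labels in the corresponding gadget of $\Omega$. A ternary gadget is the restriction of a gadget of $\Omega$. By \eqref{eq:restrict}, the components are tame.

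\paragraph{Removing a radical.} On a simple cycle we could make a radical vanish by scaling an invariant subspace. A closed walk may prescribe several subspaces on one edge, and we must average them.

\begin{lemma}\label{lem:degenerate}
If (R5) fails, we can find in polynomial time a degeneration over $\Fq$ whose orbit has smaller dimension.
\end{lemma}

\begin{proof}
Search through the triples consisting of the first edge, the last edge and the space $L_\omega$ of a walk. This finds a closed walk $\nu=(e_0,\ldots,e_n)$ of polynomial length such that $L=L_\nu$ satisfies $LL=L$ and has a nonzero radical $J$. Put $W_0=JV_{e_0}$, and let $W_i\subseteq V_{e_i}$ be the span of its images along $\nu$. Then $W_n\subseteq W_0$.

View $\nu$ as a cycle immersed in $\Omega$. Pad its fibers over the vertices to a common size, and extend the partial matchings over the edges to perfect matchings. This embeds the cycle in a finite cover. In a finite Galois cover $\tilde\Omega$ above it, with deck group $\Delta$, some power $\nu^c$ lifts to a simple cycle. On this cycle give weight $1$ to $W_i$, for $0\le i<n$, and weight $0$ to a complement. Give all other edges weight $0$. Call these weights $\xi$.

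Scaling by $s^\xi$ and letting $s\to0$ replaces the slices on the cycle by their diagonal blocks. The span around the cycle changes from $L$ to its image in $\End(W_0)\oplus\End(V_{e_0}/W_0)$. The last nonzero power of $J$ maps to zero, so the dimension drops. Hence the limit lies in the boundary $\partial$ of the orbit of $\tilde\Omega$. Choose a polynomial map $\phi$ into a rational module, equivariant under changes of basis and $\Delta$, whose zero set is $\partial$.

A basis with real weights defines a filtration. Any two filtrations come from a common basis, and the inner product of their weight vectors is well defined. With the resulting metric, the tuples of filtrations on the edges of $\tilde\Omega$ form a complete CAT(0) space, a product of cones over spherical buildings. A finite family in such a space has a unique barycenter, which minimizes the sum of squared distances. The barycenter lies in every closed convex set containing the family, since projection onto that set decreases distances \cite[II.2 and II.10A]{BH}.

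The least weight occurring in a fixed vector of a module is a continuous concave function of the filtration. Indeed, for fixed bases it is a minimum of linear functions \cite{Kempf}. Consider the filtrations for which all weights of $\tilde\Omega$ are at least $0$ and all weights of $\phi(\tilde\Omega)$ are at least $1$. They form a closed convex $\Delta$-invariant set containing $\xi$. This set contains the barycenter of the translates of $\xi$.

Barycenters are computed edge by edge. On every edge above $e$, ours is $(c/|\Delta|)\sigma_e$, where $\sigma_e$ is the unique minimizer of
\[
 \|\eta\|^2-2\sum_i\langle\eta,\xi_i\rangle.
\]
The sum runs over the visits of $\nu$ to the edge, and $\xi_i$ is the filtration given by $W_i$, dualized for a reverse visit. By uniqueness, the flag of $\sigma_e$ is defined over $\Fq$. We find it, and its rational weights, by minimizing a quadratic function for each full flag. Scaling $\Omega$ by a positive integer multiple of $\sigma$ has a limit, obtained by discarding the entries of positive weight. The lift of this limit lies in $\partial$. So the limit is outside the orbit of $\Omega$.
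\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduce}]
Apply these steps as long as possible. Dimensions and arities never exceed their initial bounds. Each step decreases, in lexicographic order, the tuple consisting of $\sum_e(\dim V_e-1)$, the number of edges, minus the number of vertices, and the orbit dimension. All four entries are polynomially bounded. When the computation branches, the first entries of the branches sum to at most the old one, so the total work is polynomial. A labeling decreases every dimension. Hence each branch enlarges the field at most $d$ times.
\end{proof}

\section{Structure of the slice group}\label{sec:group}

It remains to understand the networks on which the reductions stop.

\begin{theorem}[Reduced networks]\label{thm:structure}
Let $\Omega$ be a tame reduced network over $\Fq$. Then $p=2$, and every $V_e$ can be identified with $k^2$ or $k^2\ot k^2$ so that all vertex tensors are determinantal. Such identifications exist over $\Fq$ and can be found in polynomial time.
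\end{theorem}

Throughout this section $\Omega$ is tame and reduced.

\subsection{Long paths and the group}

\begin{lemma}\label{lem:full}
For every directed edge $e$, some closed walk $\nu$ at $e$ has $L_\nu=\End(V_e)$.
\end{lemma}

\begin{proof}
The spaces of closed walks at $e$ form a finite semigroup. Let $L$ be an idempotent in its minimal ideal. By (R5), $L$ is semisimple and contains the identity. Let $Z$ be its commutant. For a closed walk $\mu$, the space $P=LL_\mu L$ lies in a group with identity $L$, so $PP'=P'P=L$ for some $P'$. Write $1=\sum x_ix_i'$ with $x_i\in P$ and $x_i'\in P'$. For $z\in Z$, the operator $z'=\sum x_izx_i'$ satisfies $z'x=xz$ for all $x\in P$. Since $LP=P$, it belongs to $Z$. Thus $Z$ passes onto itself along every closed walk.

By Lemma~\ref{lem:pass}, $Z$ passes along every walk from $e$. Its image $Z_{e'}$ at the last edge is independent of the walk, because a fixed return walk maps it onto $Z$. For distinct legs $e_1,e_2$ of a vertex, applying $Z_{e_1}$ to the first or $Z_{\bar e_2}^T$ to the second gives the same space of tensors. There are at least three legs, so all these spaces coincide and $Z_{e_1}=Z_{\bar e_1}^T$. Also $Z$ is commutative by Lemma~\ref{lem:pass}(3). If $Z\ne k$, its primitive idempotents give a labeling, contrary to (R4). Hence $L=\End(V_e)$.
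\end{proof}

\begin{lemma}\label{lem:idem}
Let $M$ be a polynomial family of endomorphisms. Suppose that a product of two independent members has the same generic rank as $M$. For generic members $M_1,M_2$, some power $E$ of $M_1M_2$ is an idempotent with image $\im M_1$ and kernel $\ker M_2$. For generic $M$ we then have $\im ME=\im M$ and $\ker EM=\ker M$, and $EME$ is invertible on $\im E$.
\end{lemma}

\begin{proof}
The hypothesis says that a generic member is injective on the image of another. In particular $M_1M_2$ is invertible on its image, where it has finite order. The other assertions follow from the same injectivity.
\end{proof}

A \emph{channel} from $e$ to $e'$ is a tree with an entry leaf over $e$ and an exit leaf over $\bar e'$. Its other leaves are \emph{parameters}. It gives a multilinear family of maps $V_e\to V_{e'}$ that spans $L_\omega$ for the underlying walk $\omega$. Let $\rho$ be the least generic rank of a channel. By (R2) and Lemma~\ref{lem:product}, $\rho\ge2$.

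Fix a closed channel $\nu$ at an edge $e_0$ that contains a channel of generic rank $\rho$ and a walk from Lemma~\ref{lem:full}. Its values span $\End(V_{e_0})$, and every channel passing through $\nu$ has generic rank $\rho$. Apply Lemma~\ref{lem:idem} to $\nu$ and put $U=\im E$. The map $E$ is itself a value of a power of $\nu$. We extend tensors on $U$ to $V_{e_0}$ using $E$.

A \emph{feeder} is a channel that begins with $\nu$, with its entry restricted to $U$. For generic parameters it is injective and has the same image as the unrestricted channel. The \emph{compression} of a closed channel $M$ at $e_0$ is the family $EME$ on $U$. It is generically invertible if the channel begins and ends with $\nu$. Every compression is a specialization of one of this kind.

Let $H$ be the group of all invertible values of compressions. The \emph{slice group} $G\subseteq H$ is generated by the quotients $g(z)g(z')^{-1}$ of two invertible values of the same compression. It is normal in $H$, since $hg(z)$ is again a specialization of a compression for each $h\in H$. It is generated by irreducible constructible sets through the identity, so it is closed and connected \cite[Section~7.5]{Hum}. A sufficiently long product of families $g(z)g(z_0)^{-1}$ is a multilinear family $\gamma$ of gadgets that is dense in $G$.

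The group $G$ contains the scalars and spans $\End(U)$. It acts irreducibly and is therefore reductive. Let $\Gb$ be its closure in $\End(U)$ and put $\M=H\Gb$. This monoid consists of limit gadgets and contains every value of every compression. We use two standard facts.
\begin{enumerate}[label=(M\arabic*)]
\item For a maximal torus $\mathbb T$ we have $\Gb=G\overline{\mathbb T}G$ \cite{Put}. Hence for each $x\in\M$ there is $h\in H$ such that $xh$ is a diagonalizable element of $\Gb$. A power of $xh$ is then an idempotent with image $\im x$.
\item Let $Y$ consist of zero and the orbit of a highest weight vector. It is the cone over the unique closed orbit in $\mathbb P(U)$, so it is stable under $\M$. It spans $U$. Every line in $Y$ is the image of a projection in $\Gb$, obtained as a limit in a maximal torus.
\end{enumerate}

Attach feeders to three legs of a vertex and choose all parameters generically. This gives a ternary gadget $t$ on $U$ whose generic slices in all three directions are nondegenerate. In particular $t$ is concise and irreducible. Similarly, take a channel from $\bar e_0$ to $e_0$ that begins with the reverse of $\nu$ and ends with $\nu$. It gives a nondegenerate gadget $b\colon U^*\to U$.

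If $s\colon U\to U^*$ is a slice of $t$ and $g$ is a compression, then $bs$ and $bg^Ts$ are specializations of compressions. Thus $bs\in\M$. Taking quotients shows that $g\mapsto g^*=bg^Tb^{-1}$ maps $G$ onto $G$ and $\M$ into $\M$. The same holds with $b^T$ in place of $b$.

\subsection{Tensor decompositions give wires}

\begin{lemma}\label{lem:indec}
There is no decomposition $U=A\ot B$ with $\dim A,\dim B\ge2$ in which every element of $G$ has the form $\alpha\ot\beta$.
\end{lemma}

\begin{proof}
Suppose there is one. Take a feeder $\Phi$ with exit $e$, and complete it to a closed channel ending with $\nu$. By Lemma~\ref{lem:product}, its compression is $h(\alpha\ot\beta)$, where $h\in H$ is fixed and $\alpha,\beta$ involve complementary sets of parameters. Treat $A$ and $B$ as separate leaves at both ends. Lemma~\ref{lem:split} gives $V_e=A_e\ot B_e$. Both factors have dimension at least two, since $\alpha$ and $\beta$ factor through them.

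We claim that this decomposition does not depend on the completion. Otherwise two completions partition the parameters of $\Phi$ differently. The support of $\Phi$ is a product for both partitions, hence for their common refinement. Thus $V_e=C\ot D$ and $\Phi(z)x=\delta(z_J)\ot\Phi'(z')x$, where $J$ is a nonempty set of parameters and $z'$ denotes the others. Leave one $l\in J$ open, fix the other parameters generically, and substitute a product covector at $e$. Since $\Phi'$ is injective, we obtain the gadget $\xi(x)\lambda(z_l)$ with $\lambda\ne0$ and arbitrary $\xi\in U^*$. Continue from $l$ to $e_0$ by a channel ending with $\nu$. This gives $w\ot\xi\in\M$ for some $w\ne0$. But a rank-one map $h(\alpha\ot\beta)$ has a product covector $\xi$. This contradiction proves the claim.

Let $f$ be the tensor at the head of $e$. Extend the feeder through another leg $j$ of $f$. By Lemma~\ref{lem:split},
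\[
 f=f_j'(A_e,A_j,S_j)\ot f_j''(B_e,B_j,S_j'),
\]
where $A_j\ot B_j$ is the space of leg $j$ and $S_j,S_j'$ partition the remaining legs. The tensor $f_j''$ is irreducible. Indeed, a slice of rank at least two joins $B_e$ to $B_j$, and a factor on whole legs would be a factor of $f$.

Choose $j$ with $|S_j|$ least, and suppose that $i\in S_j$. Substitute in leg $i$ a product vector that does not annihilate $f$. The result is a product that separates $A_e$ and $S_i$ from $B_e$ and $S_i'$. It still has the irreducible factor $f_j''$. Therefore $j$ and all of $S_j'$ lie in $S_i'$, and $S_i\subseteq S_j\setminus\{i\}$. This contradicts the choice of $j$. So $S_j$ is empty, and $\End(A_e)$ passes onto the corresponding algebra of the extended feeder.

Repeating the argument gives an infinite walk $r$ with $\End(A_e)\subseteq\W(r)$. In the same way $\End(B_e)$ passes through a leg $j'$ with $S_{j'}'$ empty. Since $f$ has at least three legs, $j'\ne j$. By Lemma~\ref{lem:pass}(3), $\W(r)$ commutes with $\End(B_e)$. Hence $\W(r)=\End(A_e)$, contrary to (R3).
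\end{proof}

\begin{lemma}\label{lem:generic}
Let $S_1,S_2,S_3\subseteq U$ have dimension at least two. For generic $g_1,g_2,g_3\in G$, the restriction of $t$ to $g_1S_1\times g_2S_2\times g_3S_3$ is irreducible.
\end{lemma}

\begin{proof}
Otherwise one pair of legs, say the first two, has only slices of rank at most one for all $g_i$. By Lemma~\ref{lem:product}, the nonzero multilinear form
\[
 t\bigl(\gamma(y_1)\gamma(y_1')x_1,\ \gamma(y_2)\gamma(y_2')x_2,\ \gamma(y_3)\gamma(y_3')x_3\bigr),\qquad x_i\in S_i,
\]
is a product that separates $x_1$ from $x_2$. Apply Lemma~\ref{lem:split} to this tree of seven tensors. The $i$th leg of $t$ becomes $A_i\ot B_i$, and the family $\gamma(y_i)$ becomes a tensor product of two families. By Lemma~\ref{lem:indec}, $A_i$ or $B_i$ has dimension one. Since $t$ is irreducible, we may assume that all $B_i$ have dimension one. The generic maps $\gamma$ are injective, so all $x_i$ belong to the factor containing the $A_i$. This is a contradiction.
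\end{proof}

\subsection{A Boolean plane}

Let $\varepsilon\in\Gb$ be an idempotent of least rank $r\ge2$, and put $R=\varepsilon U$. By (M1), no element of $\M$ has rank strictly between $1$ and $r$. By Lemma~\ref{lem:generic}, we may fix $g_i\in G$ such that $t_0=t(g_1\cdot,g_2\cdot,g_3\cdot)$ is irreducible on $R$.

\begin{lemma}\label{lem:plane}
We have $r=2$ and $\varepsilon\Gb\varepsilon=\End(R)$. Every element of $R\ot R$ is a limit gadget.
\end{lemma}

\begin{proof}
A slice of $t_0$ is $(g_j\varepsilon)^Tsg_i\varepsilon$ for a slice $s$ of $t$. Its product with $b$ lies in $\M$, so its rank is $r$ or at most one. By irreducibility, rank $r$ occurs in each direction.

Suppose $r>2$. A sum of two singular slices has rank at most two and is singular. So the vectors $w$ with $t_0(\cdot,\cdot,w)$ singular form a linear hypersurface $\ker\ell$. A linear space of matrices of rank at most one has a common row factor or column factor. Up to exchanging $x$ and $y$, this gives
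\[
 t_0(x,y,w)=\ell(w)c_1(x,y)+a(x)c_2(y,w).
\]
For every $y$ this form has rank at most two, a contradiction. Hence $r=2$.

The invertible members of $\varepsilon G\varepsilon$ generate a closed connected subgroup of $\GL(R)$ that contains the scalars and spans $\End(R)$. It is not solvable, so it equals $\GL(R)$. Finally, a nondegenerate slice of $t_0$ gives an element $x\in\varepsilon^*\M\varepsilon$ of rank two. By (M1), $xhx$ has rank two for some $h\in H$. Then $\varepsilon h\varepsilon^*$ has rank two, and $\varepsilon hb\varepsilon^T$ is a nondegenerate element of $R\ot R$. Multiply it by $\End(R)$.
\end{proof}

An irreducible Boolean ternary tensor has a pencil of slices equivalent to $(I,A)$ with $A$ nonscalar. By the Jordan form of $A$, it lies in the $\GL_2^3$-orbit of $\EQ$ or of $\ONE$. Both orbit closures contain $\ONE$. If $p\ne2$, Lemma~\ref{lem:plane} therefore shows that $\Omega$ is wild. Thus $p=2$.

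For the same reason, no ternary limit gadget on $R$ has $\kappa\ne0$. By Lemma~\ref{lem:det},
\begin{equation}\label{eq:gauss}
\parbox{.85\linewidth}{every limit gadget whose open leaves lie over $e_0$ becomes determinantal when they are restricted to $R$.}
\end{equation}

\subsection{Boolean inputs reach every edge}

Call a subspace of $V_e$ \emph{reachable} if it is the image of a limit gadget $R^{\ot n}\to V_e$. We will show that $V_e$ itself is reachable. Then \eqref{eq:gauss} controls the whole network.

\begin{lemma}\label{lem:algebra}
Let $g(z,v)$ be a family of endomorphisms with an invertible member, and let $A(z)$ be the span of $g(z,v)$ over $v$. Some product $\A=A(z_1)\cdots A(z_n)$ is a unital algebra such that $A(z)\subseteq g\A=\A g$ for every $z$ and every invertible $g\in A(z)$.
\end{lemma}

\begin{proof}
Among products of spaces $A(z)$ that contain invertible elements, choose one of largest dimension. A power $\A$ of it contains the identity, and maximality gives $\A\A=\A$. The space $\A A(z)\A$ has the same dimension as $\A$ and contains $g\A$, $\A g$ and $A(z)$.
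\end{proof}

\begin{lemma}\label{lem:U}
The subspace $U$ is reachable.
\end{lemma}

\begin{proof}
Put $x\cdot y=b(t(x,y,\cdot))$. Left and right multiplications lie in $\M$. Reachable subspaces of $U$ are closed under $\M$ and under spans of products. Write $M_yx=x\cdot y$. Choose $y\in Y$ for which $W=\im M_y$ has largest dimension. We have $W\subseteq Y$, since left multiplications preserve $Y$. Also $R\subseteq Y$, since $\End(R)\subseteq\Gb$. Lemma~\ref{lem:generic} now gives $\dim W\ge2$.

By (M1), choose $h\in H$ such that a power $\eta$ of $M_yh$ is a projection onto $W$. Apply Lemma~\ref{lem:algebra} to the family
\[
 \eta g_1M_{g_3v}hg_2\big|_W,\qquad z=(g_1,g_2,g_3)\in G^3,\quad v\in R.
\]
This irreducible family is generically invertible and spans $\End(W)$. Its invertible members normalize $\A$. So the radical of $\A$ maps $W$ to a proper invariant subspace and must vanish. All invertible members induce the same permutation of the central idempotents of $\A$. Since they span $\End(W)$, the algebra $\A$ is simple.

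Write $W=W_1\ot W_2$ with $\A=\End(W_1)\ot1$. Every member of the family, and every limit of members, is a tensor product of two maps. By (M2), letting $g_1$ tend to a projection gives a rank-one limit with any prescribed image in $W$. Thus all vectors of $W$ are product vectors, and one $W_i$ has dimension one. If $\dim W_1=1$, a generic $A(z)$ has dimension one. This would make a generic restriction of $t$ reducible, on subspaces of dimensions $\dim W$, $2$ and $\dim W$, contrary to Lemma~\ref{lem:generic}. Hence $\A=\End(W)$. Applying $\A$ to a nonzero space $\eta gR$ shows that $W$ is reachable.

The reachable subspace $S=hW\subseteq Y$ satisfies $S\cdot y=U\cdot y$. Thus $gS\cdot y'=U\cdot y'$ for generic $(g,y')\in G\times Y$. Let $S'\subseteq Y$ be the analogous subspace for left multiplication. The group $G$ is transitive on $Y\setminus\{0\}$. Applying these equalities to bases of $S'$ and $S$ gives
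\[
 U\cdot g'S'=gS\cdot g'S'=gS\cdot U
\]
for generic $g,g'\in G$. This reachable subspace is independent of $g$ and $g'$. It therefore contains $U\cdot U=U$.
\end{proof}

\begin{proposition}\label{prop:reach}
Every $V_e$ is reachable.
\end{proposition}

\begin{proof}
For each directed edge $e'$, choose a tree $\T_{e'}$ with exit $e'$ whose set of output vectors has a closure of least dimension. Attach a feeder to each of its other leaves, and call the result $\T_{e'}^+$. By minimality the two irreducible closures are equal. Call the entries of these feeders \emph{inputs}. They range over $U$.

Take the tree of all vertices within distance $n$ behind $e$, and attach a copy of the appropriate $\T^+$ at each leaf other than the exit. For fixed parameters $z$, let $S(z)\subseteq V_e$ be the span of the outputs as the inputs $v$ vary. It is reachable by Lemma~\ref{lem:U}. We show that for large $n$ the generic $S(z)$ is independent of the parameters in any one copy of $\T^+$. Then it is constant. Since the outputs span $V_e$, it equals $V_e$.

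Consider the path from one copy to $e$. Each segment, with the subtrees hanging from it, gives a family $M(z,v)$. Its \emph{type} consists of its first and last edges and, for all $j\le d$, the spans of the two families
\[
 M(z,v)^{\ot j}\qquad\text{and}\qquad M(z,v_1)\ot\cdots\ot M(z,v_j).
\]
Types multiply under concatenation. They are finite in number, because they are defined over one finite field. By Ramsey's theorem, for large $n$ the path contains consecutive closed segments $\mu,\mu'$ of the same idempotent type.

Let $M(z,v)\in\End(V)$ be the family of $\mu$. Its span $L$ is semisimple by (R5). Its generic rank $\sigma$ is determined by the type, so Lemma~\ref{lem:idem} applies. We impose two more generic conditions on $M_1,M_2$. First, $M_1$ is nonzero in every simple factor of $L$. Second, $M_2M(z,v)M_1$ is not constant up to scale in any single input $v_l$. The second condition can be met because, by (R2), a slice of rank at least two joins that input to the exit of three consecutive copies of $\mu$.

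Let $E'\in L$ be the resulting idempotent and let $U'$ be its image. Apply Lemma~\ref{lem:algebra} to $g(z,v)=E'M(z,v)E'$ on $U'$. The invertible values of $g$ normalize $\A$ and span the semisimple algebra $E'LE'$. The radical of $\A$ generates a nilpotent ideal of that algebra. Hence $\A$ is semisimple.

\smallskip\noindent\emph{The algebra $\A$ is simple.} By Lemma~\ref{lem:U}, some limit gadget $\Xi(v)$ with inputs in $R$ has values spanning $\A$. Suppose $c_1,c_2$ are distinct primitive central idempotents. Choose $x_i=c_ix_i$ and $\xi_i=\xi_ic_i$ with $\xi_i(x_i)=1$, and put
\[
 \psi_i(v,v',v'')=\xi_i\,\Xi(v)\,\Xi(v')\,\Xi(v'')\,x_i.
\]
Then $0\ne\psi_i\in C_i^{\ot3}$, where $C_i$ is the span of the entries of $c_i\Xi$, and $C_1\cap C_2=0$. The end vectors $x_1+x_2$ and $\xi_1+\xi_2$ give $\psi_1+\psi_2$. All three tensors are determinantal by \eqref{eq:gauss}, so
\[
 \Lambda(\psi_1\ot\psi_2)=\Lambda(\psi_2\ot\psi_1).
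\]
Each term on the left lies in $C_1\ot C_2$ on at least two of the three groups of inputs. Each term on the right lies in $C_2\ot C_1$ on at least two. Both sides therefore vanish. Evaluate the left side on two product vectors $a,a'$ that differ in one input. This gives $\psi_1(a)\psi_2(a')=\psi_1(a')\psi_2(a)$. So $\psi_1/\psi_2$ is constant, contrary to $C_1\cap C_2=0$.

\smallskip\noindent\emph{The algebra $\A$ equals $\End(U')$.} Write $U'=W_1\ot W_2$ with $\A=\End(W_1)\ot1$. Every value of $g$ is a tensor product of two maps. Replacing each $\T^+$ by $\T$, with free leaves, does not change the closure of the family. By Lemma~\ref{lem:product} the new family is $\beta\ot\alpha$, where $\beta$ and $\alpha$ involve complementary sets of leaves. Now reattach the feeders. Since $A(z)\subseteq g\A$, the factor $\alpha$ is constant up to scale in all inputs. If a leaf $l$ belonged to $\alpha$, then $g$ would be constant up to scale in $v_l$. Our choice of $M_1,M_2$ excludes this.

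Thus $\alpha$ is a fixed matrix, and it is scalar because the span of $g$ contains the identity. So $E'LE'=\A$ is simple. The idempotent $E'$ is nonzero in each simple factor of $L$, so $L$ is simple. By Lemma~\ref{lem:pass}, its commutant is $\W(r)$ for the infinite walk $r$ that repeats $\mu$. By (R3) the commutant is $k$. Hence $L=\End(V)$ and $\A=\End(U')$.

\smallskip\noindent\emph{The two segments forget their entry.} Let $0\ne x\in V$. We claim that
\[
 M'M(z,v_1)x,\ \ldots,\ M'M(z,v_\sigma)x
\]
are independent for some $z,v_1,\ldots,v_\sigma$ and some value $M'$ of $\mu'$. This assertion depends only on the two types. We may therefore replace $\mu$ by a power of $\mu$, and $\mu'$ by $\mu$. In that power, first move $x$ off $\ker E'$ and then apply $\A$. The resulting vectors span $U'$, on which $M_2$ is injective. This proves the claim.

Consequently, for generic parameters, a generic $M'$ maps the span of the outputs of $\mu$ onto $\im M'$. The span of the outputs of $\mu'$ is then the sum of the images of $M'$ over its inputs. It does not depend on anything before $\mu'$, and neither does $S(z)$.
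\end{proof}

\subsection{Recognition of the coordinates}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:structure}]
Let $m_e\colon R^{\ot n}\to V_e$ be surjective limit gadgets. The pairing of $m_e$ with $m_{\bar e}$ is determinantal and has rank $\dim V_e$. By Lemma~\ref{lem:det}, we can substitute vectors so that both maps become isomorphisms from $R^{\ot j}$. Their pairing matrix has finite order, so its inverse is also determinantal.

Orient each edge. Use the basis given by $m_e$ on $V_e$ and the dual basis on $V_{\bar e}$. By \eqref{eq:gauss} and closure under contraction, every vertex tensor is determinantal in these bases. So is every vector of $V_e$. Since $\EQ$ is not determinantal, $j\le2$.

To find such bases, solve the following linear system for $N_e\in\End(V_e\ot V_e)$:
\[
 N_{\bar e}=N_e^T,\qquad N_e(u\ot u)=0\ \ (u\in V_e),\qquad
 \sum_{e\text{ a leg of }v}(f_v\ot f_v)\circ N_e=0 .
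\]
In the bases just constructed, $N_e^0=\Lambda$ is a solution. For any solution, the vertex equation extends to all limit gadgets, because internal edges cancel and substituted leaves contribute zero. Applied to $\varepsilon E$, it shows that $N_{e_0}$ preserves $R\ot R$. There it kills every $u\ot u$, and every $\xi\ot\xi$ kills its image. Hence it restricts to $\lambda(1+\tau)$ for a scalar $\lambda$, where $\tau$ exchanges the two copies. Applied to $m_e$, the equation now gives $N_e=\lambda N_e^0$ for all $e$. The solution space is thus a line defined over $\Fq$.

In dimension two, $N_e^0=1+\tau$. In dimension four,
\[
 N_e^0=1+\tau+(1+\tau_1)(1+\tau_2).
\]
The last term is the rank-one map $\omega^{-1}\ot\omega$ for a nondegenerate alternating form $\omega$, while $1+\tau$ has rank six. No other multiple of $N^0$ has these forms. So $N^0$ is defined over $\Fq$, and so is each $\omega$ up to scale. All nondegenerate alternating forms on $\Fq^4$ are equivalent. Hence $N_e^0=\Lambda$ in some basis over $\Fq$.

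Try every nonzero solution over $\Fq$, and search on each edge for such a basis. Whenever the search succeeds on all edges, Lemma~\ref{lem:det} shows that every vertex tensor is determinantal.
\end{proof}

\section{Hardness}\label{sec:hard}

We now allow $k$ to have any characteristic.

\subsection{Planar interpolation}

Let $\Gamma$ be a plane cubic multigraph whose edges are oriented and labeled by $1,\ldots,m$. For a tuple $x=(T,B_1,\ldots,B_m)$, put $T$ at every vertex, with its legs counterclockwise from a fixed start, and put $B_i$ on every edge labeled $i$. Write $Z_\Gamma(x)$ for the value. It is invariant under $\GL(V)$.

\begin{lemma}\label{lem:boolean}
Computing $Z_\Gamma(\mathbf h)$ is hard.
\end{lemma}

\begin{proof}
Counting the satisfying assignments of a planar circuit with NAND and fan-out gates is $\shP$-complete under parsimonious reductions, since crossings can be built from these gates. Let $\delta_0,\delta_1$ be the standard basis and let $\mathbf1=\delta_0+\delta_1$. Fan-out is $\EQ$, and NAND is
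\[
 \mathbf1\ot\mathbf1\ot\delta_1+\delta_1\ot\delta_1\ot(\delta_0-\delta_1).
\]
Represent an input or output unary $u$ by $u\ot\delta_0\ot\delta_0$ with a loop. Each of these tensors is $(A_1\ot A_2\ot A_3)\EQ$, where the $A_i$ have entries in $\{-1,0,1\}$. Moving the matrices to the edges proves the lemma in characteristic two.

In other characteristics, a triangle of copies of $\ONE$ gives the odd parity tensor $O$. With $D=\left(\begin{smallmatrix}1&1\\-1&1\end{smallmatrix}\right)$ we have $D^{\ot3}O=4\,\EQ$. Replace each vertex by a triangle. The old edges now carry matrices $(AD)^T(A'D)$, whose entries lie in $[-8,8]$. The value changes by a known power of $4$.
\end{proof}

The next proof follows the interpolation by words in \cite[Section~5.1]{Li4}, which Li credits to Liu and Meng.

\begin{proposition}\label{prop:hard}
If $\F$ is wild, then $\Hol(\F)$ is hard on planar instances.
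\end{proposition}

\begin{proof}
Every tree has a plane drawing with the prescribed orders at its vertices. The three open legs of a ternary gadget are then clockwise or counterclockwise. Exchanging two legs exchanges these classes and fixes $\mathbf h$. Hence $\mathbf h$ is a limit of translates of counterclockwise tuples $x$. For these, $Z_\Gamma(x)$ is the value of a planar instance, up to a known scalar.

Let $\Gamma$ have size $n$. Let $v(x)$ be the vector of all monomials of the same multidegree as $Z_\Gamma$. Its length is polynomial in $n$. By wildness, $v(\mathbf h)$ lies in the span of the vectors $v(gx)$. It suffices to find a spanning family of polynomially many $v(g_jx_j)$ in which the gadgets have polynomial size. Solving a linear system then gives
\[
 v(\mathbf h)=\sum_jc_jv(g_jx_j),\qquad Z_\Gamma(\mathbf h)=\sum_jc_jZ_\Gamma(x_j).
\]

Up to a scalar, a binary gadget is a product of slices of signatures in $\F$. A ternary gadget is one signature with unaries on all but three legs and a possibly empty product of slices on each of those legs. The monomials have degree $O(n)$ in each unary. After multiplication by a power of $\det g$, they also have degree $O(n)$ in $g$. We may therefore take all entries from a set of $O(n)$ field elements without changing any span. In characteristic $p$, choose them in an extension of polynomial size.

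For each required degree, multiplication by a slice acts linearly on the monomial vector of a matrix. Start from the single slices. Extend the words found so far by one slice whenever this enlarges the span of their monomial vectors. This stops with polynomially many words of polynomial length, and their span contains the monomial vector of every product. The vector $v(gx)$ is linear in the monomial vector of each product occurring in $x$. Thus all combinations of these words, unaries and matrices $g$ give the required family. In characteristic zero all numbers lie in one fixed number field and have polynomial bit length. Lemma~\ref{lem:boolean} finishes the proof.
\end{proof}

\subsection{Completion of the dichotomy}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:hard} proves the second assertion. Suppose $\F$ is tame and the characteristic is $p$. Proposition~\ref{prop:reduce}, Theorem~\ref{thm:structure} and Lemma~\ref{lem:eval} evaluate an instance over $\Fq$ in time polynomial in its size and $q$, uniformly in $p$. If the input field is large, represent the unary entries by polynomials over the fixed field of $\F$. The value is then a polynomial of polynomially bounded degree. Recover it by evaluations in a field of polynomial size, and reduce it modulo the defining polynomial of the input field.

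Now suppose the characteristic is zero. By tameness, some polynomial $P$ vanishes on all translates of gadget tuples and has $P(\mathbf h)\ne0$. Consider a valuation ring of $\overline{\mathbb Q}$ with residue field $\overline{\mathbb F}_p$. For all but finitely many odd $p$, the entries of $\F$ and the coefficients of $P$ lie in every such ring, and $P(\mathbf h)$ is a unit. Unaries, scalars and invertible matrices lift from the residue field. So the reduction of $P$ shows that the reduction of $\F$ is tame.

Write the input field as $\mathbb Q(\theta)$ with $\theta$ an algebraic integer. After clearing denominators, the value of an instance lies in $\mathbb Z[\theta]$ and has coordinates of polynomial bit length. For almost all $p$, the ring $\mathbb Z[\theta]/(p)$ is a product of fields of bounded degree. Evaluate the instance in these fields for polynomially many small primes, and apply the Chinese remainder theorem.
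\end{proof}

Two features of the statement deserve mention. The unaries in our hardness reduction depend on the size of the instance, whereas \cite{Li4,Li} obtain a fixed finite set for real symmetric signatures. In characteristic $p$ our unaries also range over extension fields. The theorem therefore does not classify the variant in which they are confined to one small field such as $\mathbb F_2$.

\end{document}
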